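\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Zb}{\overline{\mathbf Z}}
\newcommand{\Xb}{\overline X}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ss}{\mathcal S}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
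\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[Lifting supersingular cycles]{On lifts of supersingular cycles and the Tate conjecture for quaternionic Shimura surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact Shimura surface attached to a quaternion algebra over an arbitrary totally real field. We show that certain explicit combinations of supersingular curves on the reductions of $X$ lift to characteristic $0$, where they realise the Jacquet--Langlands correspondence isometrically. We deduce the Tate conjecture for $X$ over every number field, together with the finiteness of the Galois invariants of its geometric Brauer group.
\end{abstract}

\maketitle

\section{Introduction}

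The Tate conjecture predicts that the Galois invariant classes in the $\ell$-adic cohomology of a variety are spanned by algebraic cycles. On a Shimura variety, the invariant classes can often be counted using automorphic forms, and the natural candidates for the cycles are Shimura subvarieties. However, there can be invariant classes even when no Shimura subvariety of the right dimension exists.

In this paper, we treat the surfaces on which this happens. Let $F$ be a totally real field, and let $B$ be a quaternion division algebra over $F$ that is split at exactly two real places. The associated \emph{quaternionic Shimura surfaces} are finite unions of compact quotients of the bidisc. Write $\Gamma_L=\Gal(\Qb/L)$ and $\Xb=X_{\Qb}$. We prove:

\begin{theorem}\label{main}
Let $X$ be a smooth quaternionic Shimura surface, and let $L$ be a number field containing its reflex field. Then:
\begin{enumerate}
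\item For every prime $\ell$, the cycle class map
\[\Pic(X_L)\otimes\Q_\ell\to H^2(\Xb,\Q_\ell(1))^{\Gamma_L}\]
is surjective.
\item The group $\Br(\Xb)^{\Gamma_L}$ is finite.
\end{enumerate}
\end{theorem}

There is no hypothesis on $F$, on the two split places or on the finite ramification of $B$. Part (i) is the Tate conjecture for $X$. Part (ii) answers for these surfaces a question of Skorobogatov--Zarhin \cite{SZ}.

The cohomology of $X$ decomposes according to Hilbert modular forms $\pi$ of parallel weight $2$. The same forms occur among the functions on a finite set $\Ss$, attached to the totally definite quaternion algebra with the same finite ramification as $B$. When $\pi$ does not have CM, we deduce Theorem \ref{main} from a more precise result, which determines the intersection numbers of the divisors and their reductions.

\begin{theorem}\label{lift}
Suppose that $\pi$ does not have CM, and that the $\pi$-part of $H^2(\Xb,\Qb_\ell(1))$ contains a non-zero class fixed by an open subgroup of Galois. Assume that the level is sufficiently small. Then there is a Hecke-equivariant map $\theta$ from the $\pi$-isotypic functions $\phi\colon\Ss\to\Qb$ to $\NS(\Xb)\otimes\Qb$, such that
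\[\theta(\phi)\cdot\overline{\theta(\phi)}=-2\sum_{x\in\Ss}|\phi(x)|^2.\]
For infinitely many primes $p$, one can choose $\theta$ so that $\theta(\phi)$ reduces, at a place above $p$, to the explicit combination \eqref{z} of supersingular rational curves.
\end{theorem}

For Hilbert modular surfaces, the Tate conjecture is due to Harder--Langlands--Rapoport \cite{HLR}, with the CM case completed by Murty--Ramakrishnan \cite{MR} and Klingenberg \cite{Kli}. Compact surfaces were studied by Lai \cite{Lai} and Flicker--Hakim \cite{FH}. In these works, the classes attached to non-CM forms are accounted for by Hirzebruch--Zagier curves and their quaternionic analogues. Ichino--Prasanna \cite{IP} compare the Hodge structures attached to quaternion algebras with the same split real places. In characteristic $p$, Tian--Xiao \cite{TX19} showed that, at inert primes, supersingular cycles span the Tate classes attached to forms with generic Satake parameters. Xiao--Zhu \cite{XZ} have generalised this result to many Shimura varieties.

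The difficulty in general is that $X$ contains Shimura curves only if the two split embeddings agree on a subfield of index $2$ in $F$. For example, take $F$ to be a cyclic cubic field and $\pi$ to be the base change of a non-CM elliptic newform that transfers to $B$. Then $\pi$ contributes Tate classes, but $X$ has no Shimura curves at all. Our construction uses neither special cycles in characteristic $0$ nor period relations. It produces divisor classes, and does not single out curves that represent them.

\subsection{Methods}

If $\pi$ is as in Theorem \ref{lift}, then a twist of its Galois representation extends to a representation $\rho_0$ over a proper subfield of $F$. We use the image of $\rho_0$ to select primes $p$ at which Frobenius carries one split place to the other, and at which the characteristic polynomial $T^2-aT+p$ of $\rho_0$ has roots whose ratio is not a root of unity. The device of using one $\ell$-adic image to find primes with distinct Satake parameters, and then applying $p$-adic Hodge theory at those primes, appears in work of Weiss \cite{Wei} on Siegel modular forms.

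By work of Tian--Xiao \cite{TX16}, the reduction of $X$ at such a prime contains two families of rational curves indexed by $\Ss$. Weighting them by $\phi$ gives two divisor classes, whose self-intersections grow with $p$. Our main observation is that the plane they span is similar to the quadratic algebra generated by a root of $T^2-aT+p$, in such a way that the first class corresponds to that root. The class $z$ corresponding to $1$ therefore has self-intersection independent of $p$.

The formula for $z$ has a large denominator. In Proposition \ref{integral}, we prove that $z$ is nevertheless integral, up to a factor independent of $p$. Away from $p$, the reason is that Frobenius is invertible on the $\ell$-adic lattice of $\rho_0$. At $p$, we use integral $p$-adic Hodge theory. Divisors of bounded degree are parametrised by a scheme of finite type, so $z$ lifts to characteristic $0$ once $p$ is large.

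For CM forms, a single prime suffices, and we lift the whole plane using the theorem of Berthelot--Ogus \cite{BO}.

\subsection{The structure of this paper}

Section \ref{s:surfaces} recalls the cohomology of $X$ and counts its Tate classes. Section \ref{s:modp} describes the supersingular curves and the lifting criteria. In Section \ref{s:primes}, we construct $\rho_0$ and choose the primes $p$. We prove Theorem \ref{lift} in Section \ref{s:lift}, treat CM forms in Section \ref{s:cm}, and deduce Theorem \ref{main} in Section \ref{s:main}.

\section{Quaternionic Shimura surfaces}\label{s:surfaces}

We view $\Qb$ as a subfield of $\C$. Let $\sigma,\tau\colon F\to\Qb$ be the two embeddings at which $B$ splits. We identify $F$ with $\sigma(F)$, and choose $g\in\Gamma_\Q$ with $g|_F=\tau$. N\'eron--Severi groups and integral cohomology groups are taken modulo torsion, except in Section \ref{s:main}.

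\subsection{Cohomology}

Let $G=\mathrm{Res}_{F/\Q}B^\times$, let $K\subseteq G(\A_f)$ be a neat compact open subgroup, and let $X$ be the canonical model of
\[G(\Q)\backslash(\C\setminus\mathbf R)^2\times G(\A_f)/K.\]
It is a smooth projective surface, usually geometrically disconnected, whose canonical class $K_X$ is ample. Pullback and pushforward show that Theorem \ref{main}(i) for one level implies it for every larger level. We are therefore free to shrink $K$.

By \cite{MS}, we have $H^1(X(\C),\Q)=0$, and there is a Hecke-equivariant decomposition
\[H^2(X(\C),\Qb(1))=H^2_{\mathrm{res}}\oplus\bigoplus_\pi\pi_f^K\otimes W(\pi),\qquad\dim W(\pi)=4.\]
Here $\pi$ runs over the automorphic representations of $G(\A)$ that correspond to Hilbert cusp forms of parallel weight $2$. The space $H^2_{\mathrm{res}}$ is spanned by the two invariant $(1,1)$-forms on each component. It is defined over $\Q$, so it is spanned by divisors, by the Lefschetz $(1,1)$ theorem.

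Let $B'$ be the totally definite quaternion algebra over $F$ with the same finite ramification as $B$, identify $(B'\otimes\A_f)^\times$ with $G(\A_f)$, and put
\[\Ss=B'^\times\backslash G(\A_f)/K.\]
By the Jacquet--Langlands correspondence, each $\pi_f^K$ occurs exactly once in the space of functions on $\Ss$. We identify it with this space of functions.

\subsection{Galois representations}

Let $\omega$ be the central character of $\pi$, which has finite order, and let $a_{\mathfrak p}$ be its Hecke eigenvalues. They satisfy $\overline{a_{\mathfrak p}}=\omega(\mathfrak p)^{-1}a_{\mathfrak p}$. For each embedding $\iota\colon\Qb\to\Qb_\ell$, there is an irreducible representation
\[\rho=\rho_{\pi,\iota}\colon\Gamma_F\to\GL_2(\Qb_\ell)\]
in which the arithmetic Frobenius at a good prime $\mathfrak p\nmid\ell$ has characteristic polynomial $T^2-a_{\mathfrak p}T+\omega(\mathfrak p)N\mathfrak p$ \cite{Tay}. It is de Rham with two consecutive Hodge--Tate weights at each embedding, and is crystalline at the primes above $\ell$ where $\pi$ is unramified \cite{Ski}. Put $\rho^g(h)=\rho(g^{-1}hg)$.

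We say that $\pi$ has \emph{CM} if it is isomorphic to a non-trivial twist of itself. In that case, $\rho$ is induced from a subgroup of index $2$, on which it is a sum of two characters whose ratio has infinite order. Otherwise, $\rho$ remains irreducible on every open subgroup, and we have:

\begin{theorem}[{\cite[Prop.\ 0.1]{Dim}}]\label{image}
If $\pi$ does not have CM, then, for all but finitely many $\ell$ and for all $\iota$, the image of the reduction of $\rho_{\pi,\iota}$ contains a conjugate of $\SL_2(\F_\ell)$.
\end{theorem}

For $\ell\ge5$, the group $\SL_2(\F_\ell)$ is perfect and is generated by elements of order $\ell$. Hence, for any fixed number field $L\supseteq F$, the same conclusion holds on $\Gamma_{L(\zeta_\ell)}$.

Write $W_\iota(\pi)=W(\pi)\otimes_\iota\Qb_\ell$ for the multiplicity space of $\pi_f^K$ in $H^2(\Xb,\Qb_\ell(1))$.

\begin{theorem}\label{galois}
There is a number field $L$, independent of $\iota$, such that
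\[W_\iota(\pi)|_{\Gamma_L}\simeq\Hom(\rho^g,\rho)|_{\Gamma_L}.\]
\end{theorem}

\begin{proof}
By the computation of the zeta function of $X$, due to Langlands \cite{Lan} and Reimann \cite{Rei}, the semisimplification of $W_\iota(\pi)$ over the Galois closure of $F$ is $\rho^\vee\otimes(\rho^g)^\vee(1)$, up to a finite order character that is independent of $\iota$. The representation is semisimple by the main theorem of \cite{Nek}. Finally, $\det\rho$ is the cyclotomic character on the kernel of $\omega$.
\end{proof}

\subsection{Tate classes}

By a \emph{Tate class}, we mean a class fixed by an open subgroup of Galois.

\begin{definition}
We call $\pi$ \emph{exceptional} if $\rho$ and $\rho^g$ are isomorphic on some open subgroup of $\Gamma_\Q$. Put $r(\pi)=0$ if $\pi$ is not exceptional. If $\pi$ is exceptional, put $r(\pi)=2$ if it has CM, and $r(\pi)=1$ otherwise.
\end{definition}

By the Chebotarev density theorem, an isomorphism on a given open subgroup amounts to equalities between algebraic numbers, namely traces of Frobenius. It therefore holds for all $\iota$ as soon as it holds for one. In particular, $r(\pi)$ is independent of $\iota$, and is the same for all Galois conjugates of $\pi$.

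\begin{lemma}\label{count}
The space of Tate classes in $W_\iota(\pi)$ has dimension $r(\pi)$.
\end{lemma}

\begin{proof}
By Theorem \ref{galois}, this space is $\Hom_N(\rho^g,\rho)$ for a small open subgroup $N$. If $\pi$ does not have CM, apply Schur's lemma. If $\pi$ has CM, then each of $\rho|_N$ and $\rho^g|_N$ is a sum of two distinct characters. Their determinants agree, so they share both characters or neither.
\end{proof}

Until Section \ref{s:main}, we fix an exceptional $\pi$. We shrink $K$ so that $\omega\circ\Nrd$ is trivial on it. We fix a Galois number field $L\supseteq F$ such that $\Gamma_L$ fixes the components of $\Xb$ and
\begin{equation}\label{End}
W_\iota(\pi)|_{\Gamma_L}\simeq\End(\rho)|_{\Gamma_L}\qquad\text{for all }\iota.
\end{equation}

\section{Divisors in characteristic $p$}\label{s:modp}

For $K$ sufficiently small, the integral canonical models of $X$ \cite{Kis} are the localisations of one smooth model over a ring of $S$-integers of $L$ \cite[Thm.\ 2.2.1]{Lov}. After enlarging the finite set $S$, this model is projective. For a place $w$ of $\Qb$ above a large prime $p$, let $X_w$ be its fibre over $\overline\F_p$. The Hecke correspondences away from $p$ act on $X_w$. Throughout, we discard finitely many $p$, so that $p\ge5$ is unramified in $L$, the algebra $B$ is split above $p$, and $K=K^pK_p$ with $K_p$ maximal.

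\subsection{Supersingular curves}

Let $\Frob_w\in\Gamma_\Q$ be an arithmetic Frobenius element at $w$.

\begin{definition}
We say that $w$ is \emph{adjacent} if $\Frob_w|_F=\tau$. We then write $\mathfrak p$ for the prime of $F$ below $w$, and $q=p^f$ for its norm.
\end{definition}

For an adjacent place, $\sigma$ and $\tau$ both induce the prime $\mathfrak p$, we have $f\ge2$, and $\Frob_w^f$ is a Frobenius element at $\mathfrak p$.

\begin{theorem}\label{curves}
Let $w$ be adjacent. Then $X_w$ contains two families of smooth rational curves $(C_x)_{x\in\Ss}$ and $(C'_x)_{x\in\Ss}$, indexed equivariantly for $G(\A_f^p)$ as $K^p$ varies, such that:
\begin{enumerate}
\item The curves in each family are pairwise disjoint, and
\[C_x\cdot C_x=-2p,\qquad C'_x\cdot C'_x=-2p^{f-1}.\]
\item There is a value $\xi$ of $\omega$ such that, for all $\phi\in\pi_f^K$ and $x\in\Ss$,
\[\sum_y(C_x\cdot C'_y)\phi(y)=\xi a_{\mathfrak p}\phi(x).\]
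\end{enumerate}
\end{theorem}

\begin{proof}
When $p$ is inert in $F$, this is contained in \cite{TX19}. Since $F$ may have no inert primes, we deduce the general case from \cite{TX16}, where $p$ need only be unramified.

By \cite[\S\S4, 6]{TX16}, the two Goren--Oort divisors $D,D'$ are smooth and meet transversally. They are the zero loci of the partial Hasse invariants and, suitably labelled, satisfy
\[D=p\omega_1-\omega_2,\qquad D'=p^{f-1}\omega_2-\omega_1,\qquad K_X=2\omega_1+2\omega_2\]
in $\NS(X_w)\otimes\Q$, where $\omega_1,\omega_2$ are the two Hodge classes. By \cite[Thm.\ 5.2]{TX16}, each of $D$ and $D'$ is a $\mathbf P^1$-bundle over $\Ss$, and $D\cap D'$ is isomorphic to the analogue $\Ss_0$ of $\Ss$ with Iwahori level at $\mathfrak p$. These identifications are equivariant for $G(\A_f^p)$. Let $C_x$ and $C'_x$ be the fibres of $D$ and $D'$.

We first identify the two resulting equivariant maps $\Ss_0\to\Ss$. Let $I_p\subseteq K_p$ be the level of $\Ss_0$ at $p$, and put $\Delta=B'^\times\cap K_p$ and $\Delta_0=B'^\times\cap I_p$. By weak approximation, the limits of $\Ss$ and $\Ss_0$ over $K^p$ are the quotients of $G(\A_f^p)$ by the closures of $\Delta$ and $\Delta_0$. As $B'$ is definite, these two groups are discrete modulo the centre. An equivariant map is therefore left multiplication by an element $b$ that conjugates $\Delta_0$ into $\Delta$ modulo the centre. The commutators of $\Delta_0$ generate the $F$-algebra $B'$, so $b$ normalises $B'$. By the Skolem--Noether theorem, $b$ is a central multiple of some $\gamma\in B'^\times$. Since $\Delta_0$ is dense in the compact group $I_p$, we have $\gamma I_p\gamma^{-1}\subseteq K_p$. Exactly two maximal compact subgroups contain $I_p$. Hence, each of our maps is one of the two degeneracy maps, followed by a central translation.

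In particular, $D'\cdot C_x=D\cdot C'_x=q+1$. Together with the adjunction formula, this gives two linear equations for the degrees of $\omega_1,\omega_2$ on each curve. The solutions are $(-1,p)$ on $C_x$ and $(p^{f-1},-1)$ on $C'_x$, and (i) follows.

If the two degeneracy maps are different, then $(C_x\cdot C'_y)$ is the matrix of $T_{\mathfrak p}$ up to a central translation, which gives (ii). Otherwise, it is $q+1$ times a central translation. For $\phi\ne0$, the hermitian intersection matrix of $\sum\phi(x)C_x$ and $\sum\phi(x)C'_x$ would then have determinant a positive multiple of $4q-(q+1)^2<0$. But both classes are $\pi$-isotypic, so they are orthogonal to $K_X$ on each component. This contradicts the Hodge index theorem.
\end{proof}

\subsection{Crystalline cohomology}

Let $k$ be a finite extension of the residue field of $L$ at $w$, large enough that $\NS(X_w)$ is generated by line bundles on $X_k$. Let $H=H^2_{\mathrm{cris}}(X_k/W(k))$, with its Frobenius $\Phi$ and its Hodge filtration.

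\begin{proposition}\label{crys}
For all but finitely many $p$, the following hold.
\begin{enumerate}
\item The crystalline comparison isomorphism identifies the invariants of the Galois group of $W(k)[1/p]$ on $H^2(\Xb,\Z_p(1))$ with $H^{\Phi=p}\cap\Fil^1$. It respects Hecke operators and the intersection pairing on each component.
\item Let $e$ be a Hecke operator away from $p$, with coefficients in a number field $E$, that is idempotent on cohomology. For $\lambda\mid p$, the dimension of $e(H\otimes_{\Z_p}E_\lambda)^{\Phi=p}$ over $E_\lambda$ is at most the multiplicity of $1$ as an eigenvalue of the Frobenius of $k$ on $eH^2(\Xb,\Qb_\ell(1))$, for $\ell\ne p$.
\item An element of $\NS(X_w)\otimes\Q_p$ whose crystalline class lies in $H$ belongs to $\NS(X_w)\otimes\Z_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
For large $p$, the Hodge and de Rham cohomology groups of our model are torsion-free, and $H^0(X_w,\Omega^1)=H^1(X_w,\OO)=0$. Part (i) is then the integral comparison theorem of Fontaine--Messing and Faltings \cite{FM,Fal}, combined with the full faithfulness of the Fontaine--Laffaille functor. For (ii), vectors with $\Phi=p$ that are independent over $E_\lambda$ remain so over $W(k)\otimes_{\Z_p}E_\lambda$. The linear Frobenius acts on them by $\#k$, and its characteristic polynomial on the image of $e$ agrees with the $\ell$-adic one, by \cite[Thm.\ 2]{KM}.

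For (iii), it suffices to show that $\Pic(X_w)/p\to H^2_{\mathrm{dR}}(X_w)$ is injective. We argue as Ogus does for K3 surfaces \cite[\S1]{Ogu}. This map is the composite
\[\Pic(X_w)/p\to H^1(\OO^\times/\OO^{\times p})\to H^1(\Omega^1_{d=0})\to H^2(\Omega^{\ge1})\to H^2_{\mathrm{dR}}(X_w).\]
The first and third arrows are always injective. The kernel of the second is a quotient of $H^0(\Omega^1)$, by the Cartier exact sequence, and that of the fourth is a quotient of $H^1(\OO)$.
\end{proof}

\subsection{Lifting criteria}

We use two criteria. The first is the $p$-adic Lefschetz $(1,1)$ theorem.

\begin{theorem}[{\cite[Thm.\ 3.8]{BO}}]\label{BO}
If the crystalline class of a line bundle on $X_k$ lies in $\Fil^1H[1/p]$, then a positive power of that bundle lifts to the model of $X$ over $W(k)$.
\end{theorem}

The second is a standard boundedness argument. Both give classes on $\Xb$, since $\NS(X_{\Qb_p})=\NS(\Xb)$.

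\begin{lemma}\label{bounded}
Let $R>0$. For all but finitely many $p$ and all $w\mid p$, every $y\in\NS(X_w)$ that is orthogonal to $K_X$ on each component and satisfies $y\cdot y\ge-R$ is the specialisation of an element of $\NS(\Xb)$.
\end{lemma}

\begin{proof}
By the Hodge index theorem, we may work on one component, and $-R\le y\cdot y\le0$. For $m\ge2$, a line bundle of class $y+mK_X$ has no $H^2$, by Serre duality. Its Euler characteristic is
\[\chi(\OO)+\tfrac12\bigl(y\cdot y+m(m-1)K_X\cdot K_X\bigr),\]
which is positive for some $m$ depending only on $X$ and $R$. Thus $y+mK_X$ is the class of an effective divisor, whose Hilbert polynomial lies in a finite set independent of $p$. Relative effective divisors with these Hilbert polynomials form a scheme of finite type over our ring of $S$-integers. Away from finitely many primes this scheme is flat, and then each of its $\overline\F_p$-points lifts to a $\Zb_p$-point.
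\end{proof}

\section{Descent and distinctness of Satake parameters}\label{s:primes}

In this section, we find adjacent places at which the Satake parameters of $\pi$ are in general position. Let $F_0\subsetneq F$ be the fixed field of the group generated by $\Gamma_F$ and $g$, and let $\epsilon$ be the cyclotomic character.

\subsection{Descent to $F_0$}

The first step of the next proof follows Ribet's treatment of $\Q$-curves \cite{Rib}.

\begin{proposition}\label{descent}
Suppose that $\pi$ does not have CM. Then there are finite order characters $\psi$ and $\delta$, and a pure compatible system $\rho_{0,\iota}\colon\Gamma_{F_0}\to\GL_2(\Zb_\ell)$, with Frobenius polynomials defined over a number field, such that
\[\rho_{0,\iota}|_{\Gamma_F}\simeq\rho_{\pi,\iota}\otimes\psi,\qquad\det\rho_{0,\iota}=\epsilon\delta\qquad\text{for all }\iota.\]
\end{proposition}

\begin{proof}
Fix $\iota$ with $\ell$ large, and a normal open subgroup $N\subseteq\Gamma_L$ of $\Gamma_\Q$ on which $\rho\simeq\rho^g$. For every $h\in\Gamma_{F_0}$, there is a matrix $A(h)$, unique up to scalars, with
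\[\rho(hnh^{-1})=A(h)\rho(n)A(h)^{-1}\qquad(n\in N).\]
Choose representatives $h_i$ for $\Gamma_{F_0}/\Gamma_F$, normalise $A(h_i)$ to have determinant $\epsilon(h_i)$, and put $A(h_ih)=A(h_i)\rho(h)$ for $h\in\Gamma_F$. Then $A$ is continuous, and $\det A/\epsilon$ takes values in a finite group of roots of unity. Hence, so does the scalar $2$-cocycle $A(h)A(h')A(hh')^{-1}$. By Tate's theorem that $H^2(\Gamma_{F_0},\Q/\Z)=0$ \cite[\S6]{Ser}, multiplying $A$ by a locally constant function with values in the roots of unity gives a homomorphism $\rho_0$. It has the two stated properties.

By \cite[Thm.\ 5.5.1]{BLGGT}, for $\ell\ge7$, a finitely ramified, totally odd, two-dimensional representation of a totally real field belongs to a pure compatible system, provided that it is Hodge--Tate regular, potentially diagonalisable above $\ell$, and residually irreducible over the $\ell$-th cyclotomic extension. Every complex conjugation lies in $\Gamma_F$, so $\rho_0$ is totally odd. Residual irreducibility follows from Theorem \ref{image}. The conditions above $\ell$ can be checked on open subgroups, and they hold for $\rho$, which is in the Fontaine--Laffaille range \cite[Lem.\ 1.4.3]{BLGGT}. The two stated properties pass to the other members of the system, by the Chebotarev density theorem.
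\end{proof}

\subsection{The choice of primes}

\begin{proposition}\label{primes}
Suppose that $\pi$ does not have CM. There is a number field $E$ with the following property. For infinitely many $p$, there are an adjacent place $w\mid p$ and a totally real element $a\in\OO_E$ such that, if $\alpha,\beta$ are the roots of $T^2-aT+p$, then:
\begin{enumerate}
\item $\alpha/\beta$ is not a root of unity.
\item $a_{\mathfrak p}/(\alpha^f+\beta^f)$ is a root of unity in $E$.
\item For every $\iota$ with $\ell\ne p$, the matrix $\rho_{0,\iota}(\Frob_w)$ is a root of unity times a matrix with characteristic polynomial $T^2-aT+p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ contain the Frobenius traces of the system $\rho_0$, the values of $\psi$ and the square roots of the values of $\delta$. Fix one $\iota$. Since $\rho$ is irreducible on every open subgroup, the image of the coset $g\Gamma_F$ under $\rho_0$ is Zariski dense in $\PGL_2$. All the eigenvalues lie in one finite extension of $\Q_\ell$, which has finitely many roots of unity. Hence, the elements of $g\Gamma_F$ whose eigenvalue ratio is not a root of unity form a non-empty open set. By the Chebotarev density theorem, this set contains $\Frob_w$ for places $w$ above infinitely many $p$.

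Such a place is adjacent. As $\Frob_w\in\Gamma_{F_0}$, the prime of $F_0$ below $w$ has norm $p$. Divide the eigenvalues of $\rho_0(\Frob_w)$ by a square root of $\delta(\Frob_w)$, and call the results $\alpha$ and $\beta$. Then $\alpha\beta=p$ and $a=\alpha+\beta\in E$, and purity shows that $a$ is totally real. Up to a common root of unity in $E$, the numbers $\alpha^f,\beta^f$ are the roots of the Hecke polynomial at $\mathfrak p$. This proves (ii), and shows that $a$ is integral. Part (iii) is the compatibility of the system.
\end{proof}

\begin{proposition}\label{cmprimes}
Suppose that $\pi$ has CM. For infinitely many $p$, there is an adjacent place $w\mid p$ such that the ratio of the roots of the Hecke polynomial at $\mathfrak p$ is not a root of unity.
\end{proposition}

\begin{proof}
On a small normal open subgroup $N$ of $\Gamma_\Q$, we have $\rho\simeq\rho^g\simeq\chi\oplus\chi'$, where $\eta=\chi/\chi'$ has infinite order. Conjugation by $g$ permutes $\chi$ and $\chi'$, and some element of $\Gamma_F$ interchanges them. After changing $g$ within $g\Gamma_F$, we may assume that $g$ fixes $\eta$. Choose $m\ge1$ with $g^m\in N$. For $n\in N$, we then have
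\[\eta\bigl((gn)^m\bigr)=\eta(g^m)\eta(n)^m,\]
which is not a root of unity for $n$ in a non-empty open set. By the Chebotarev density theorem, there are places $w$, above infinitely many $p$, with $\Frob_w\in gN$ and with $\eta(\Frob_w^m)$ of infinite order. They are adjacent, and $f$ divides $m$, so they have the required property.
\end{proof}

\section{Proof of Theorem \ref{lift}}\label{s:lift}

In this section, $\pi$ does not have CM. We first fix some data that do not depend on $p$.

\subsection{A lattice of rank four}

The function $u=\omega^{-1}\circ\Nrd$ is defined both on the components of $\Xb$ and on $\Ss$. Since $\pi^\vee\simeq\pi\otimes u$, the symmetric bilinear forms
\[b(y,y')=y\cdot(uy'),\qquad b'(\phi,\phi')=\sum_{x\in\Ss}\phi(x)\phi'(x)u(x)\]
are non-degenerate on $\pi_f^K\otimes W(\pi)$ and on $\pi_f^K$ respectively. A Hecke operator has the same adjoint for both forms. By Schur's lemma, $b$ is the tensor product of $b'$ and a non-degenerate form on $W(\pi)$.

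Fix $\phi\in\pi_f^K$, with algebraic integer values, such that $b'(\phi,\phi)\ne0$. Fix a Hecke operator $e$ that projects $\pi_f^K$ onto the line of $\phi$, and that kills the other Hecke modules in the cohomology of $X$. Enlarge the field $E$ of Proposition \ref{primes} to a Galois number field over which $\phi$, $e$ and $\omega$ are defined. Then
\[\Lambda=eH^2(X(\C),E(1))\cap H^2(X(\C),\OO_E(1))\]
is an $\OO_E$-lattice of rank $4$, on which $b$ is non-degenerate.

For each prime $\lambda$ of $E$, of residue characteristic $\ell$, choose an embedding $\iota$ inducing $\lambda$. Let $\Gamma_L$ act on $M_2(\Qb_\ell)$ by conjugation through $\rho_{0,\iota}$. This action preserves the form $\Tr(yy'^*)$, where $*$ denotes the adjugate.

\begin{lemma}\label{lattice}
There is an integer $M\ge1$ such that, for every $\lambda$, there is a $\Gamma_L$-equivariant isometry $\vartheta\colon\Lambda\otimes\Qb_\ell\to M_2(\Qb_\ell)$ with
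\[M\vartheta(\Lambda\otimes\Zb_\ell)\subseteq M_2(\Zb_\ell),\qquad M\cdot M_2(\Zb_\ell)\subseteq\vartheta(\Lambda\otimes\Zb_\ell).\]
\end{lemma}

\begin{proof}
By \eqref{End}, both spaces are isomorphic to $1\oplus\ad^0\rho$. The two summands are irreducible and orthogonal, and each has a unique invariant form up to scalars. Rescaling an isomorphism on each summand gives $\vartheta$.

It suffices to show that the two lattices coincide for almost all $\lambda$. We may assume that $\ell$ is odd and that $b$ is perfect at $\lambda$. By Theorem \ref{image}, we may also assume that $\ad^0\rho|_{\Gamma_L}$ is residually irreducible. By Burnside's theorem and Nakayama's lemma, $\Gamma_L$ then spans $\Zb_\ell\times\End(\mathfrak{sl}_2(\Zb_\ell))$. Hence, every stable lattice has the form $c_1\Zb_\ell\oplus c_2\,\mathfrak{sl}_2(\Zb_\ell)$. If the lattice is self-dual, then $c_1$ and $c_2$ are units.
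\end{proof}

\subsection{A class of bounded norm}

Let $w\mid p$ and $a$ be as in Proposition \ref{primes}, with $p$ large. Put
\[t=\alpha^f+\beta^f,\qquad s_n=\frac{\alpha^n-\beta^n}{\alpha-\beta}.\]
These are totally real elements of $\OO_E$, and neither $t$ nor $s_f$ is zero. By Theorem \ref{curves}, the matrix $(C_x\cdot C'_y)$ acts on $\pi_f^K$ by $\kappa t$, for a root of unity $\kappa\in E$. Its transpose, which is also a Hecke operator, acts by $\kappa^{-1}t$. Put $\phi'=-\kappa^{-1}\phi$ and
\[Z=\sum_x\phi(x)C_x,\qquad Z'=\sum_x\phi'(x)C'_x.\]
These classes are fixed by $e$, and satisfy
\begin{equation}\label{table}
\begin{aligned}
Z\cdot C_x&=-2p\,\phi(x),&\qquad Z\cdot C'_x&=-t\,\phi'(x),\\
Z'\cdot C_x&=-t\,\phi(x),&Z'\cdot C'_x&=-2p^{f-1}\phi'(x).
\end{aligned}
\end{equation}
The class that we will lift is
\begin{equation}\label{z}
z=z(\phi)=\frac{s_{f-1}Z+Z'}{s_f}\in\NS(X_w)\otimes E.
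\end{equation}

Let $\mathcal A=E[T]/(T^2-aT+p)$, with the $E$-linear involution $T^*=a-T$. Evaluating at $\alpha$ and $\beta$ shows that
\[s_{f-1}T+(T^*)^{f-1}=s_f.\]
Hence, there is a unique linear map $j\colon\mathcal A\to\NS(X_w)\otimes E$ with
\[j(T)=Z,\qquad j\bigl((T^*)^{f-1}\bigr)=Z',\qquad j(1)=z.\]

\begin{lemma}\label{gram}
\begin{enumerate}
\item We have $b(j(y),j(y'))=-c\Tr(yy'^*)$ for all $y,y'\in\mathcal A$, where $c$ is a root of unity times $b'(\phi,\phi)$. In particular, $j$ is injective.
\item For every $\nu\in\Gal(E/\Q)$, we have $\nu(z)\cdot\overline{\nu(z)}=-2\sum_x|\nu\phi(x)|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the basis $T,(T^*)^{f-1}$, the form $\Tr(yy'^*)$ has matrix
\[Q=\begin{pmatrix}2p&t\\t&2p^{f-1}\end{pmatrix}.\]
Let $u(C)$ be the value of $u$ on the component that contains a curve $C$. Put $c=\sum\phi(x)^2u(C_x)$ and $c'=\sum\phi'(x)^2u(C'_x)$. Using \eqref{table} to compute $b(Z,Z')$ in two ways gives $-tc=-tc'$, so $c=c'$. Thus, the matrix of $b$ on $Z,Z'$ is $-cQ$. The functions $u(C_x)$ and $u(x)$ transform in the same way under $G(\A_f^p)$, which acts transitively on the limit of the sets $\Ss$. Their ratio is therefore a constant root of unity. This proves (i).

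Similarly, the hermitian intersection matrix of $\nu(Z),\nu(Z')$ is $-\nu(Q)\sum|\nu\phi(x)|^2$. The coefficients in \eqref{z} are totally real, and $\Tr(1)=2$, so (ii) follows.
\end{proof}

\subsection{Integrality}

\begin{proposition}\label{integral}
If $p$ is sufficiently large, then $M^2z\in\NS(X_w)\otimes\OO_E$.
\end{proposition}

\begin{proof}
We may assume that $p$ is unramified in $E$ and is prime to $M$ and to $b'(\phi,\phi)$. We check integrality at each prime $\lambda$ of $E$.

\emph{Case 1: $\lambda\nmid p$.} By the Kummer sequence, the cokernel of the cycle class map on $\NS(X_w)\otimes\Z_\ell$ is the Tate module of $\Br(X_w)$, which is torsion-free. It therefore suffices to show that the class of $M^2z$ lies in $\Lambda\otimes\Zb_\ell$. Here we identify the cohomology of $X_w$ with that of $\Xb$.

Let $h\in\GL_2(\Zb_\ell)$ be the matrix with characteristic polynomial $T^2-aT+p$ given by Proposition \ref{primes}(iii). Divisor classes on $X_w$ are fixed by a power of $\Frob_w$ that lies in $\Gamma_L$. Their images under $\vartheta$ thus commute with a power of $h$. As $\alpha/\beta$ is not a root of unity, these images lie in $\Qb_\ell[h]$. By Lemma \ref{gram}(i),
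\[\vartheta\circ j\colon\mathcal A\otimes\Qb_\ell\to\Qb_\ell[h]\]
is a similitude for the norm forms. Both algebras are isomorphic to $\Qb_\ell\times\Qb_\ell$, and a similitude preserves or interchanges the two isotropic lines. Hence, $\vartheta\circ j$ is an algebra isomorphism followed by multiplication by the image of $1$. Evaluating at $T$, we find that
\[\vartheta(Z)=\vartheta(z)h\qquad\text{or}\qquad\vartheta(Z)=\vartheta(z)h^*.\]
The class $Z$ is integral, and both $h$ and $h^*$ lie in $\GL_2(\Zb_\ell)$. By Lemma \ref{lattice}, we have $M\vartheta(z)\in M_2(\Zb_\ell)$, and so $M^2z\in\Lambda\otimes\Zb_\ell$.

\emph{Case 2: $\lambda\mid p$ and $\lambda\nmid a$.} The recurrence $s_{n+1}=as_n-ps_{n-1}$ gives $s_f\equiv a^{f-1}\pmod p$. Thus, the denominator in \eqref{z} is a unit at $\lambda$.

\emph{Case 3: $\lambda\mid p$ and $\lambda\mid a$.} Now $T^2-aT+p$ is an Eisenstein polynomial over $E_\lambda$. Hence, $\mathcal A_\lambda$ is a ramified quadratic extension, with uniformiser $T$ and ring of integers $\OO_\lambda[T]$.

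Let $v$ generate the $\Gamma_L$-invariants of $\Lambda\otimes\OO_\lambda$. Since $p\nmid M$, the matrix $\vartheta(v)$ is a unit multiple of the identity, so $b(v,v)$ is a unit. By Proposition \ref{crys}(i), $v$ gives a vector $v'\in(H\otimes\OO_\lambda)^{\Phi=p}$, fixed by $e$, such that $b(v',v')$ is a unit.

For $\ell\ne p$, the Frobenius of $k$ acts on $eH^2(\Xb,\Qb_\ell(1))$ with eigenvalues $1$, $1$ and $(\alpha/\beta)^{\pm m}$, where $m=[k:\F_p]$. By Proposition \ref{crys}(ii), the space $e(H\otimes E_\lambda)^{\Phi=p}$ has dimension at most $2$, so it equals $j(\mathcal A_\lambda)$. Write $v'=j(y)$. By Proposition \ref{crys}(iii), $j(y)$ lies in $\NS(X_w)\otimes\OO_\lambda$. By Lemma \ref{gram}(i), the norm of $y$ is a unit, so $y$ is a unit of the field $\mathcal A_\lambda$. It follows that
\[1\in\OO_\lambda y+\OO_\lambda T.\]
Since $j(y)$ and $j(T)$ are integral at $\lambda$, so is $z=j(1)$.
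\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
Fix a $\Z$-basis $(\gamma_i)$ of $\OO_E$. By Proposition \ref{integral}, we can write $M^2z=\sum\gamma_iy_i$ with $y_i\in\NS(X_w)$. Each $y_i$ is a linear combination of the conjugates $\nu(z)$, with coefficients that are independent of $p$. These conjugates are isotypic for conjugates of $\pi$, so they are orthogonal to $K_X$ on each component. On such classes, the hermitian intersection form is negative definite. By Lemma \ref{gram}(ii) and the triangle inequality, $-y_i\cdot y_i$ is bounded independently of $p$.

Proposition \ref{primes} supplies infinitely many $p$. By Lemma \ref{bounded}, for all but finitely many of them, every $y_i$ lifts to $\NS(\Xb)$, and hence $z(\phi)$ lifts to $\NS(\Xb)\otimes E$.

Formula \eqref{z} defines a linear map on the whole of $\pi_f^K$, which commutes with the Hecke operators away from $p$. These operators act irreducibly on $\pi_f^K$ and preserve the image of specialisation. Hence, every value of this map lifts. Specialisation is injective, so we obtain a map $\theta$ into the $\pi$-part of $\NS(\Xb)\otimes\Qb$. It also commutes with the Hecke operators at $p$, which act on both sides by the same scalars. Finally, the proof of Lemma \ref{gram}(ii) applies to every element of $\pi_f^K$, and gives the intersection formula.
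\end{proof}

\section{Forms with complex multiplication}\label{s:cm}

\begin{theorem}\label{cm}
Suppose that $\pi$ is exceptional and has CM. Then the $\pi$-part of $\NS(\Xb)\otimes\Qb$ has dimension $2\dim\pi_f^K$.
\end{theorem}

\begin{proof}
Let $e$ be a Hecke operator with rational coefficients that projects the cohomology onto the sum of the isotypic parts of the Galois conjugates of $\pi$. Write $4n$ for the dimension of this sum. Choose $w\mid p$ as in Proposition \ref{cmprimes}, with $p$ large. The conclusion of that proposition holds for every conjugate of $\pi$.

The Hecke polynomial at $\mathfrak p$ has distinct roots, so $|a_{\mathfrak p}|^2=a_{\mathfrak p}^2/\omega(\mathfrak p)\ne4q$. By Theorem \ref{curves}, the two families of curves therefore give an injection of $\pi_f^K\oplus\pi_f^K$ into $\NS(X_w)\otimes\Qb$. Summing over the conjugates of $\pi$, we find that $e(\NS(X_w)\otimes\Q)$ has dimension at least $2n$.

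By \eqref{End} and the choice of $w$, the eigenvalue $1$ of the Frobenius of $k$ on $eH^2(\Xb,\Qb_\ell(1))$ has multiplicity $2n$. By Proposition \ref{crys}(ii), the space $eH[1/p]^{\Phi=p}$ has dimension at most $2n$. On the other hand, by Lemma \ref{count}, the Tate classes in $eH^2(\Xb,\Q_p(1))$ form a space of dimension $2n$. Enlarging $L$ before choosing $p$, we may assume that $\rho|_{\Gamma_L}$ is reducible for all $\iota$, so that $\Gamma_L$ fixes these classes. By Proposition \ref{crys}(i), they give a $2n$-dimensional subspace of $eH[1/p]^{\Phi=p}\cap\Fil^1$. Hence,
\[eH[1/p]^{\Phi=p}\subseteq\Fil^1.\]
By Theorem \ref{BO}, the whole of $e(\NS(X_w)\otimes\Q)$ lifts to $\NS(\Xb)\otimes\Q$. Thus, $e(\NS(\Xb)\otimes\Q)$ has dimension at least $2n$, and the upper bound given by Lemma \ref{count} is attained for every conjugate of $\pi$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

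\begin{proof}[Proof of Theorem \ref{main}]
The space $H^2_{\mathrm{res}}$ is spanned by divisors. For each $\pi$, the Tate classes in the $\pi$-part have dimension $r(\pi)\dim\pi_f^K$, by Lemma \ref{count}. By Theorems \ref{lift} and \ref{cm}, they are spanned by divisors at a sufficiently small level, and hence, by pushforward, at level $K$. Thus, $\NS(\Xb)\otimes\Q_\ell$ is the space of all Tate classes. The sum of the $\Gamma_L$-conjugates of a divisor is defined over $L$, so part (i) follows on taking $\Gamma_L$-invariants.

For part (ii), we may enlarge $L$, so that Theorem \ref{galois} applies to all the $\pi$ that occur, \eqref{End} applies to the exceptional ones, and $\rho|_{\Gamma_L}$ is reducible for the CM ones. Let $\mathcal T_\ell$ be the cokernel of $\NS(\Xb)\otimes\Z_\ell\to H^2(\Xb,\Z_\ell(1))$. By the Kummer sequence, $\Br(\Xb)$ contains $\bigoplus_\ell\mathcal T_\ell\otimes\Q_\ell/\Z_\ell$ with finite index. The space $\mathcal T_\ell\otimes\Q_\ell$ is isomorphic to the orthogonal complement of the divisor classes, so it has no invariants, by part (i). Hence, each summand has finitely many invariants.

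It remains to show that $\mathcal T_\ell/\ell$ has no trivial constituent for large $\ell$. The representation $\mathcal T_\ell\otimes\Qb_\ell$ is a sum of members of finitely many compatible systems, of three kinds:
\begin{itemize}
\item $\ad^0\rho$, for $\pi$ exceptional without CM;
\item the infinite order characters $(\chi/\chi')^{\pm1}$, for $\pi$ exceptional with CM;
\item $\Hom(\rho^g,\rho)$, for $\pi$ not exceptional.
\end{itemize}
Those of the first kind are residually irreducible for large $\ell$, by Theorem \ref{image}. In the other two cases, some Frobenius element does not have $1$ as an eigenvalue. For the third kind, take one at which $\rho$ and $\rho^g$ have different traces: their determinants agree, so they have no common eigenvalue. The eigenvalues of this Frobenius element are fixed algebraic numbers, and so are congruent to $1$ modulo only finitely many primes.
\end{proof}

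\begin{remark}
The proof also gives the Picard number. If $\Xb$ has $h$ connected components, then
\[\operatorname{rank}\NS(\Xb)=2h+\sum_\pi r(\pi)\dim\pi_f^K.\]
\end{remark}

\end{document}
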